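\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb,fullpage}
\numberwithin{equation}{section}
\newtheorem{mainth}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bD}{\mathbb{D}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\ddc}{\mathrm{dd}^c}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{Equidistribution of prescribed multipliers in H\'enon families}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine how the complex H\'enon maps having a cycle with a prescribed
multiplier are distributed in parameter space. In the full family of compositions
of H\'enon maps of degree $d$, with fixed or varying Jacobian, and for every
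$w\in\bC^*$, the normalized hypersurfaces of maps having an $n$-cycle with
multiplier $w$ converge to $\ddc L$, where $L$ is the positive Lyapunov exponent.
This includes the parabolic and period-doubling loci and the volume-preserving
family. The multiplier may depend on $n$, with exponential rate of growth or
decay smaller than $\log d$. In an arbitrary holomorphic family, every limit
current dominates $\ddc L$. The proof uses Yomdin theory, a large deviation bound
for multipliers and a length--area argument. It depends on a rigidity theorem:
no other invariant measure lies below the equilibrium measure of a H\'enon map
in the plurisubharmonic order.
\end{abstract}

\maketitle

\section{Introduction}

Brolin's theorem \cite{Br} describes the limit distribution of preimages under a
polynomial, and Levin \cite{Le} found its counterpart for the centers of the
Mandelbrot set. In the space of polynomials of a given degree, the hypersurfaces of
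maps with an $n$-cycle of multiplier $w$ converge to the bifurcation current. This is
due to Bassanelli--Berteloot \cite{BB} for $|w|\le1$, and to Buff--Gauthier \cite{BG}
and Gauthier \cite{Ga} for all $w$. Moving multipliers are treated in \cite{BG} in
degree two and by Okuyama \cite{Ok} in all degrees. All these proofs rely on critical
points.

Polynomial automorphisms of $\bC^2$ have no critical points.
Bedford--Lyubich--Smillie \cite[Theorem 3]{BLSb} compared their Lyapunov exponent $L$
with the Green function of the Mandelbrot set. They showed that sinks, or Siegel balls
in the volume-preserving case, of every large period occur near each parameter where
$L$ is not harmonic; see Dujardin--Lyubich \cite{DL} for the later bifurcation theory.
To our knowledge, the distribution of these parameters has not been determined. General
potential theory, as used for endomorphisms in \cite{AB}, leaves out an unspecified
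set of multipliers, and so gives nothing for a particular value such as $w=\pm1$.
Here we prove equidistribution for every multiplier.

\subsection{Full H\'enon families}

A H\'enon map is a composition
\begin{equation}\label{eq:henon}
 f=h_{q-1}\circ\cdots\circ h_0,\qquad h_j(x,y)=(p_j(x)-b_jy,\,x),
\end{equation}
where $p_j$ is a polynomial of degree $d_j\ge2$ and $b_j\in\bC^*$. Its degree is
$d=\prod d_j$ and its Jacobian is $b=\prod b_j$. Every polynomial automorphism of
$\bC^2$ of positive entropy is conjugate to such a map \cite{FM}. In a
\emph{holomorphic family} $(f_\lambda)_{\lambda\in\Lambda}$, the $d_j$ are fixed and
the coefficients are holomorphic on a connected complex manifold $\Lambda$. In a
\emph{full family}, the $p_j$ range over all monic centered polynomials, and each
$b_j$ is either fixed or ranges over $\bC^*$.

Let $\mu_\lambda$ be the equilibrium measure of $f_\lambda$, and let $L(\lambda)$ be
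its positive Lyapunov exponent. The function $L$ is plurisubharmonic (psh)
\cite{BS3}, and the bifurcation current is
\[
 T:=\ddc L,\qquad \ddc=(i/\pi)\partial\bar\partial .
\]
The multipliers of a cycle of period $n$ are the two eigenvalues of $Df^n$ along it.
Suppose that the family contains a hyperbolic map, as every full family does. Then,
off a proper analytic subset of $\Lambda$, the fixed points of $f_\lambda^n$ are
simple, and a constant number $\nu(n)\sim d^n$ of them have exact period $n$. The
product over the cycles of exact period $n$,
\[
 p_n^*(\lambda,w):=\prod\det\bigl(Df_\lambda^n-w\,\mathrm{Id}\bigr),
\]
extends holomorphically to $\Lambda\times\bC$. We write $\Per^*(n,w)$ for the current
of integration on the divisor of $p_n^*(\cdot,w)$.

\begin{mainth}\label{th:main}
Let $(f_\lambda)$ be a full family of degree $d$, and let $(w_n)$ be a sequence in
$\bC^*$ with
\begin{equation}\label{eq:target}
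 \limsup_{n\to\infty}\frac1n\bigl|\log|w_n|\bigr|<\log d .
\end{equation}
Then $\nu(n)^{-1}\log|p_n^*(\cdot,w_n)|-n^{-1}\log|w_n|\to L$ in
$L^1_{\rm loc}(\Lambda)$, and hence
\[
 \lim_{n\to\infty}\frac1{\nu(n)}\Per^*(n,w_n)=T .
\]
In particular, $\nu(n)^{-1}\Per^*(n,w)\to T$ for every $w\in\bC^*$.
\end{mainth}

Take for example $(x^2+c-by,x)$ with $b\ne0$ fixed. Then $2T$ is a probability measure
on the $c$-plane, and it plays the role of the harmonic measure of the Mandelbrot
set. It is the limit distribution of the parabolic parameters ($w=1$) and of the
period-doubling parameters ($w=-1$). It is also that of the sinks with a given
multiplier when $|b|<1$, and of the elliptic cycles with a given rotation number when
$b=1$. Parameters are always counted with multiplicity. We do not treat targets beyond
\eqref{eq:target}, for which a different limit can appear already in dimension one
\cite{BG,Ok}.

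The proof depends on our second result.

\begin{mainth}\label{th:rigid}
Let $f$ be a H\'enon map with equilibrium measure $\mu$, and let $\mu'$ be a compactly
supported $f$-invariant probability measure. If $\int\phi\,d\mu'\le\int\phi\,d\mu$ for
every continuous psh function $\phi$ on $\bC^2$, then $\mu'=\mu$.
\end{mainth}

The analogous statement is false for $z\mapsto z^d$, as $\mu'=\delta_0$ shows.

\subsection{Arbitrary holomorphic families}

For any holomorphic family, set
\[
 P_n(\lambda,w):=\prod_{f_\lambda^n(z)=z}\det\bigl(Df_\lambda^n(z)-w\,\mathrm{Id}\bigr),
\]
the fixed points being counted with multiplicity.

\begin{mainth}\label{th:general}
Let $(f_\lambda)$ be a holomorphic family of H\'enon maps of degree $d$, and let
$(w_n)$ satisfy \eqref{eq:target}.
\begin{enumerate}
\item[(i)] Along any subsequence with $P_n(\cdot,w_n)\not\equiv0$, every limit $S$ of
the currents $(nd^n)^{-1}[P_n(\cdot,w_n)=0]$ satisfies $S\ge T$.
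\item[(ii)] If the family contains a hyperbolic map and $|w_n|^{1/n}\to1$, then the
conclusions of Theorem \ref{th:main} hold.
\end{enumerate}
\end{mainth}

The difficulty is that a single cycle might have a multiplier within $\exp(-cd^n)$ of
$w_n$ over an open set of parameters. In \cite{BG,Ga,Ok} this is excluded by a
comparison principle and the global structure of the parameter space. We use the local
inequality (i) instead. To prove it, we join the equations ``$z$ is periodic with
multiplier $w_n$'' to a generic perturbation along a complex line. The solutions of
the perturbed equations have full entropy. Theorem \ref{th:rigid} shows that they keep
it while the perturbation is reduced to a doubly exponentially small size. At that
size, a length--area argument shows that the solutions which can still move have
smaller entropy. They are therefore negligible.

Section \ref{sec:prelim} collects known facts and states three entropy estimates.
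Theorems \ref{th:main} and \ref{th:general} are proved in Section \ref{sec:main}, and
Theorem \ref{th:rigid} in Section \ref{sec:rigid}. The entropy estimates are proved in
Appendix \ref{sec:app}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Potential-theoretic and dynamical preliminaries}

The letters $C$ and $c$ denote positive constants independent of $n$. We use the
following facts, in which the constants are locally uniform in the parameter.

\begin{enumerate}
\item[(F1)] \cite{BS1,FS} The Green functions $G^\pm$ are psh and locally H\"older
continuous. The set of points with bounded orbit is the compact set
$K=\{G^+=G^-=0\}$. On compact sets,
$G_k:=d^{-k}\log\sqrt{1+\|f^k\|^2}=G^++O(d^{-k})$.
\item[(F2)] \cite{BS3,BLSa} The measure $\mu$ depends continuously on $f$. It is
Bernoulli, and it is the unique measure of maximal entropy $\log d$. Its exponents
are $L\ge\log d$ and $\log|b|-L\le-\log d$.
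\item[(F3)] \cite{FM,BLSb} The map $f^n$ has $d^n$ fixed points with multiplicity,
and they equidistribute to $\mu$. The mean over these points of
$n^{-1}\log(\text{spectral radius of }Df^n)$ tends to $L$.
\end{enumerate}

The orbit of $z=(x_0,x_{-1})$ is described by
\begin{equation}\label{eq:chain}
 p_j(x_j)=x_{j+1}+b_jx_{j-1},
\end{equation}
where the indices of $p_j,b_j,d_j$ are read modulo $q$. Set
\[
 E_n(\lambda,z):=f_\lambda^n(z)-z,\qquad \tau_n(\lambda,z):=\tr Df_\lambda^n(z).
\]
If $\|E_n\|\le1$, then \eqref{eq:chain}, applied where $|x_j|$ is largest, shows that
$z,\dots,f_\lambda^n(z)$ lie in a bounded set independent of $n$. So for $\|a\|<1$ the
equation $E_n(\lambda,z)=a$ has $d^n$ solutions with multiplicity. The product of a
holomorphic function over these solutions is holomorphic in $(\lambda,a)$.

\subsection{Entropy preliminaries}\label{sec:entropy}

Here the family is defined near a closed disk $\overline\Delta\subset\bC$. Let $V$ be a
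large closed bidisk such that $\frac12V$ contains the bounded set just mentioned. Put
\[
 Y_n:=\{Z=(\lambda,z_0,\dots,z_{n-1})\in\overline\Delta\times V^n:
 z_{i+1}=f_\lambda(z_i)\}\subset\bC^{2n+1}.
\]
We identify $Z$ with $(\lambda,z_0)$ and write $\pi(Z)=\lambda$. An \emph{$r$-box} is a
polydisk all of whose radii equal $r$. A sequence of sets $A_n\subset Y_n$ is
\emph{thin} if there is $\eta>0$ such that, for every $r>0$ and all large $n$, the set
$A_n$ is covered by at most $d^ne^{-\eta n}$ $r$-boxes.

\begin{lemma}\label{lem:birkhoff}
Let $\phi$ be continuous on $\overline\Delta\times\bC^2$ and let $\e>0$. The subsets of
$Y_n$ defined by
\[
 \Bigl|\frac1n\sum_{i<n}\phi(\lambda,z_i)-\int\phi(\lambda,\cdot)\,d\mu_\lambda\Bigr|\ge\e
\]
are thin.
\end{lemma}

\begin{lemma}\label{lem:valence}
Let $\Phi_n$ be $(\lambda,E_n)$ or $(E_n,\tau_n-\zeta_n(\lambda))$, where $\zeta_n$ is
holomorphic and bounded by $e^{Cn}$ on a fixed neighborhood of $\overline\Delta$. For
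large $n$ there are sets $\cE_n\subset\bC^3$ of volume at most $e^{-n^2}$, containing
the critical values of $\Phi_n$, with the following property. For every $\e>0$ there
is $r>0$ such that, for large $n$ and all $y\notin\cE_n$, each $r$-box contains at most
$e^{\e n}$ points of $Y_n\cap\Phi_n^{-1}(y)$.
\end{lemma}

In particular, for $y\notin\cE_n$, a thin sequence of sets contains at most
$d^ne^{-cn}$ points of $\Phi_n^{-1}(y)$.

\begin{proposition}\label{prop:ld}
Suppose that $|b(\lambda_0)|\le1$ and $0<\ell<L(\lambda_0)$. After shrinking $\Delta$
around $\lambda_0$, there are $\eta,A>0$ such that the following holds, with
$\rho=e^{-An}$, for all large $n$ and all $\lambda\in\Delta$. At least
$d^n(1-e^{-\eta n})$ of the solutions of $E_n(\lambda,z)=a$ are given, for
$a\in\bD_\rho^2$, by holomorphic functions $z(a)$ with disjoint graphs such that
\[
 |\tau_n(\lambda,z(a))|\ge e^{\ell n},\qquad
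 |\tau_n(\lambda,z(a))-\tau_n(\lambda,z(0))|\le1 .
\]
\end{proposition}

For a single map, the exponential equidistribution theorem of
de Th\'elin--Dinh--Kaufmann \cite{DDK} implies that non-saddle periodic points are
exponentially rare. We need uniformity in $\lambda$ and a sharp bound for the
multipliers, and we do not use their theorem.

\section{Proofs of Theorems \ref{th:main} and \ref{th:general}}\label{sec:main}

Fix $(w_n)$ satisfying \eqref{eq:target}, and put
$\zeta_n(\lambda):=w_n+b(\lambda)^n/w_n$. Then
$\det(Df_\lambda^n-w_n\mathrm{Id})=-w_n(\tau_n-\zeta_n)$. Let
$\Phi_n:=(E_n,\tau_n-\zeta_n)$. For $y=(a,a')\in\bC^2\times\bC$ with $\|a\|<1$, set
\[
 U_n(\lambda,y):=\frac1{nd^n}\sum_{E_n(\lambda,z)=a}
 \log|\tau_n(\lambda,z)-\zeta_n(\lambda)-a'| .
\]
This function is psh, and
\[
 u_n:=U_n(\cdot,0)=\frac1{nd^n}\log|P_n(\cdot,w_n)|-\frac1n\log|w_n| .
\]

\begin{proposition}\label{prop:local}
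Let $\Lambda$ be a disk, and let $n\to\infty$ along a sequence with
$u_n\not\equiv-\infty$. For every smooth compactly supported $\chi:\Lambda\to[0,1]$,
\[
 \liminf_{n\to\infty}\int\chi\,\ddc u_n\ge\int\chi\,T .
\]
\end{proposition}

By a partition of unity, it suffices to prove this on a small disk $\Delta$ around a
given point $\lambda_0$. Exchanging the two coordinates conjugates $f^{-1}$ to a map of
the form \eqref{eq:henon}. Replacing $(f,w_n)$ by $(f^{-1},1/w_n)$ subtracts $\log|b|$
from both $u_n$ and $L$. We may therefore assume that $|b(\lambda_0)|\le1$.

Choose $\ell<\log d$ larger than the upper limit in \eqref{eq:target}. Take $\Delta$ so
small that $|b|<e^\ell$, that $\zeta_n=o(e^{\ell n})$ uniformly, and that Proposition
\ref{prop:ld} holds. Fix the numbers $\eta$ and $\rho$ of that proposition, call the
solutions it provides \emph{good}, and put
\[
 M:=e^{\eta n/2}.
\]
At a good fixed point, $|\tau_n|$ is comparable to the spectral radius of
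$Df_\lambda^n$. Hence by (F3), for $y\in\bD_\rho^3$,
\begin{equation}\label{eq:split}
 U_n(\lambda,y)=L(\lambda)+o(1)+\frac1{nd^n}\sum_{z\text{ not good}}
 \log|\tau_n-\zeta_n-a'| .
\end{equation}
The term $o(1)$ is uniformly bounded, and for each $\lambda$ it tends to $0$ uniformly
in $y$. The sum has at most $d^ne^{-\eta n}$ terms, each bounded above by $Cn$.

\begin{lemma}\label{lem:line}
There are points $y=y_n\in\bD_\rho^3\setminus\{0\}$ such that:
\begin{enumerate}
\item[(a)] $\int_0^{2\pi}\|U_n(\cdot,e^{-t+i\theta}y)-L\|_{L^1(\Delta)}\,d\theta\to0$
for $t=0$ and for $t=M$;
\item[(b)] the measure of $\{\theta\in[0,2\pi]:e^{i\theta}y\in\cE_n\}$ tends to $0$;
\item[(c)] $sy$ is a regular value of $\Phi_n$ for almost every $s\in\bC$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $|\gamma|\le e^{Cn}$, the mean of $\bigl|\log|\gamma-e^{-t}a'|\bigr|$ over
$a'\in\bD_\rho$ is at most $Cn+t$. Since $e^{-\eta n}M\to0$, \eqref{eq:split} shows
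that the means over $y\in\bD_\rho^3$ of the quantities in (a) tend to $0$. The same is
true of the quantity in (b), because $\rho^{-6}e^{-n^2}\to0$. Property (c) holds for
almost every $y$, by the theorems of Sard and Fubini.
\end{proof}

Consider the analytic set of points of $\Delta\times\bC^2$ where $\Phi_n=sy$ for some
$|s|<2$, and regard $s$ as a holomorphic function on it. By (c), its components on
which $s$ is not constant are curves, and each contains at most countably many critical
points of $\Phi_n$. Let $\Gamma$ be the normalization of their union. It maps into
$Y_n$, and we measure lengths, areas and diameters on $\Gamma$ with the Euclidean metric
of $\bC^{2n+1}$.

For all but countably many $s_0$, the fiber $\Phi_n^{-1}(s_0y)$ is reduced and lies on
these curves. For such $s_0$,
\[
 \ddc U_n(\cdot,s_0y)=(nd^n)^{-1}\pi_*[s=s_0],
\]
where $[s=s_0]$ is a divisor on $\Gamma$. Letting $s_0\to0$ gives
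\begin{equation}\label{eq:zeros}
 \ddc u_n\ge(nd^n)^{-1}\pi_*[s=0].
\end{equation}
For $0\le t\le M$ define
\begin{gather*}
 m_t:=\frac1{nd^n}\ddc\log\max\{|s|,e^{-t}\},\qquad g_t:=\min\{\log^+|1/s|,t\},\\
 v_t(\lambda):=\int_0^{2\pi}U_n(\lambda,e^{-t+i\theta}y)\,\frac{d\theta}{2\pi}.
\end{gather*}
Thus $m_t$ is the mean of the measures $(nd^n)^{-1}[s=e^{-t+i\theta}]$. Since
$v_M\le v_t\le v_0$, property (a) gives
\begin{equation}\label{eq:mt}
 \ddc g_t=nd^n(m_0-m_t),\qquad
 \pi_*m_t=\ddc v_t\to T\quad\text{uniformly in }t\in[0,M].
\end{equation}
For almost every $\lambda$, each point of $\Gamma$ above $\lambda$ contributes a zero
to the holomorphic function of $s$ whose logarithmic modulus is $nd^nU_n(\lambda,sy)$.
Jensen's formula therefore yields
\begin{equation}\label{eq:horizontal}
 H_n:=\frac1{nd^n}\int_\Gamma g_M\,\ddc|\lambda|^2
 \le\int_\Delta(v_0-v_M)\,\ddc|\lambda|^2\to0 .
\end{equation}

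\begin{lemma}\label{lem:thin}
If $(A_n)$ is thin and $\Delta'\Subset\Delta$, then $m_0(A_n\cap\pi^{-1}\Delta')\to0$.
\end{lemma}

\begin{proof}
The angles $\theta$ with $e^{i\theta}y\notin\cE_n$ contribute $O(e^{-cn})$, by Lemma
\ref{lem:valence}. For the other angles, the mass of $\ddc U_n(\cdot,e^{i\theta}y)$ on
$\Delta'$ is at most $C\|U_n(\cdot,e^{i\theta}y)\|_{L^1(\Delta)}$. Their contribution
tends to $0$ by (a) and (b).
\end{proof}

Estimate \eqref{eq:horizontal} says that $\lambda$ hardly moves between the levels
$|s|=1$ and $|s|=e^{-M}$. Theorem \ref{th:rigid} gives the same conclusion for most
points of the orbit.

\begin{lemma}\label{lem:energy}
For every $\Delta'\Subset\Delta$,
\[
 I_n:=\frac1{n^2d^n}\int_{\pi^{-1}\Delta'}g_M\,\ddc\|Z\|^2\to0 .
\]
\end{lemma}

\begin{proof}
Let $\pi_i(Z)=(\lambda,z_i)$. On $\Delta\times\bC^2$, define measures and a positive
current of bidimension $(1,1)$ by
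\[
 \bar m_t:=\frac1n\sum_{i<n}(\pi_i)_*m_t,\qquad
 S_n:=\frac1{n^2d^n}\sum_{i<n}(\pi_i)_*\bigl(g_M[\Gamma]\bigr).
\]
They are supported in $\Delta\times V$, and $\ddc S_n=\bar m_0-\bar m_M$. By
\eqref{eq:mt} and Lemmas \ref{lem:birkhoff} and \ref{lem:thin},
$\bar m_0\to\int\mu_\lambda\,dT(\lambda)$. We may pass to a subsequence along which
$\bar m_M$ converges. By \eqref{eq:mt}, its limit is $\int\mu'_\lambda\,dT(\lambda)$
for some probability measures $\mu'_\lambda$ on $V$. Since $\bar m_M$ is a time
average, $\mu'_\lambda$ is $f_\lambda$-invariant for $T$-almost every $\lambda$.

Let $\psi$ be a real test function on $\Delta$, and let $\phi$ be a smooth psh function
on $\bC^2$. Put $e_n:=\langle S_n,\psi^2\ddc\|z\|^2\rangle$. We expand
$\ddc(\psi^2\phi)$ and apply the Cauchy--Schwarz inequality to the mixed terms:
\begin{equation}\label{eq:parts}
 \int\psi^2\phi\,d(\bar m_0-\bar m_M)
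 =\langle S_n,\psi^2\ddc\phi\rangle+O\bigl(\sqrt{e_nH_n}+H_n\bigr).
\end{equation}
The choice $\phi=\|z\|^2$ shows that $e_n$ is bounded, so the error term tends to $0$.
Hence
\[
 \int\psi^2\Bigl(\int\phi\,d\mu_\lambda-\int\phi\,d\mu'_\lambda\Bigr)\,dT(\lambda)\ge0 .
\]
Let $\psi$ vary, and let $\phi$ run through a countable set which is dense among
continuous psh functions. We find that $\mu'_\lambda$ satisfies the hypothesis of
Theorem \ref{th:rigid} for $T$-almost every $\lambda$. Thus
$\mu'_\lambda=\mu_\lambda$, and \eqref{eq:parts} with $\phi=\|z\|^2$ gives $e_n\to0$.
Finally, $I_n\le e_n+H_n/n$ if $\psi=1$ on $\Delta'$.
\end{proof}

Fix disks with $\operatorname{supp}\chi\subset\Delta''\Subset\Delta'\Subset\Delta$. We
call a component of $\{|s|<e^{-t}\}\subset\Gamma$ \emph{large} if its diameter exceeds
$1/n$, and \emph{small} otherwise.

\begin{lemma}\label{lem:large}
There are a regular value $t\in[M/2,M]$ of $-\log|s|$ and a nonempty set
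$B_n\subset Y_n$ with $\#B_n\le Cn^4d^n/M$ such that every point above $\Delta''$ of a
large component of $\Omega:=\{|s|<e^{-t}\}$ is within distance $1/n$ of $B_n$.
\end{lemma}

\begin{proof}
We work above $\Delta'$. By Lemma \ref{lem:energy}, the set $\{g_M\ge M/2\}$ has area
at most $Cn^2d^n/M$. By \eqref{eq:mt}, the Dirichlet integral of $g_M$ is at most
\[
 Cnd^n\int_0^Mm_t(\pi^{-1}\Delta')\,dt\le Cnd^nM .
\]
The coarea formula and the Cauchy--Schwarz inequality give
$\int_{M/2}^M\operatorname{length}\{g_M=t\}\,dt\le Cn^{3/2}d^n$. So for some regular
value $t$,
\begin{equation}\label{eq:lengtharea}
 \operatorname{area}(\Omega)+\operatorname{length}(\partial\Omega)\le Cn^2d^n/M .
\end{equation}

Let $r=1/(2n)$, and let $p$ be a point of a large component above $\Delta''$. Denote by
$A_p$ the area of $\Omega$, and by $l_p$ the length of $\partial\Omega$, in the ball
$B(p,r)$. By the coarea formula, there is $r'\in[r/2,r]$ such that
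$\Omega\cap\partial B(p,r')$ has length at most $2A_p/r$. Let $\Omega'$ be the
component of $\Omega\cap B(p,r')$ containing $p$. It reaches $\partial B(p,r')$, so its
diameter is at least $r/2$.

This diameter is at most the length of $\partial\Omega'$. Indeed, let $F$ be a complex
linear form of norm one. By the open mapping theorem, every value taken by
$\operatorname{Re}F$ on $\Omega'$ is also taken on $\partial\Omega'$. So the
oscillation of $\operatorname{Re}F$ on $\Omega'$ is at most that length. We conclude
that
\[
 r/2\le l_p+2A_p/r .
\]
Let $B_n$ be a maximal $2r$-separated set of such points $p$, or any single point if
there are none. Summing the last inequality over $B_n$ and using
\eqref{eq:lengtharea} gives the bound for $\#B_n$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:local}]
Put $\e_n:=\sqrt{I_n}+1/n$ and
\[
 \psi_n(Z):=\max\Bigl\{0,\ \chi(\lambda)-\frac{\dist(Z,B_n)^2}{\e_nn}\Bigr\}.
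\]
The sets $Y_n\cap\{\psi_n>0\}$ are thin. Indeed, fix $r>0$. A point of such a set
differs from some point of $B_n$ by at least $r$ in at most $\e_nn/r^2$ coordinates.
There are $e^{o(n)}$ ways to choose these coordinates and their values up to $r$, while
$\#B_n\le Cn^4d^ne^{-\eta n/2}$. Hence $\int\psi_n\,dm_0\to0$ by Lemma \ref{lem:thin}.

For each $p\in B_n$ the function $\|Z\|^2-\|Z-p\|^2$ is pluriharmonic. So
$\psi_n+\|Z\|^2/(\e_nn)+C|\lambda|^2$ is a maximum of finitely many psh functions, if
$C$ is large in terms of $\chi$. Integrating by parts on $\Gamma$ and using
\eqref{eq:mt}, we obtain
\[
 \int\psi_n\,dm_t=\int\psi_n\,dm_0-\frac1{nd^n}\int g_t\,\ddc\psi_n
 \le\int\psi_n\,dm_0+\frac{I_n}{\e_n}+CH_n\to0 .
\]
By Lemma \ref{lem:large}, we have $\chi\le\psi_n+n^{-2}$ on the boundaries of the large
components of $\Omega$. These boundaries therefore contribute $o(1)$ to
$\int\chi\,dm_t$.

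A small component whose closure meets $\pi^{-1}(\operatorname{supp}\chi)$ is relatively
compact in $\Gamma$. So $s$ maps it properly onto the disk of radius $e^{-t}$, with
some degree $k$. The component contains $k$ zeros of $s$, its boundary has $m_t$-mass
$k/(nd^n)$, and $\lambda$ varies by at most $1/n$ on its closure. By \eqref{eq:zeros}
and \eqref{eq:mt},
\[
 \int\chi\,\ddc u_n\ge\int\chi\,dm_t-o(1)=\int\chi\,T-o(1).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:general}(i)]
Fix a chart of $\Lambda$ and a direction in it. On almost every line with this
direction, none of the functions $u_n$ is identically $-\infty$. Apply Proposition
\ref{prop:local} on these lines and integrate over them, using Fatou's lemma. This
shows that the coefficient of $S-T$ in the chosen direction is a positive measure.
Since the direction is arbitrary, $S\ge T$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{th:main} and \ref{th:general}(ii)]
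We first find $\lambda_*\in\Lambda$ such that, for large $n$, every eigenvalue $\gamma$
of $Df^n_{\lambda_*}$ at a fixed point of $f^n_{\lambda_*}$ satisfies
\begin{equation}\label{eq:gap}
 |\gamma-w_n|\ge|w_n|/2 .
\end{equation}
In Theorem \ref{th:general}(ii), take a hyperbolic map. Apart from finitely many
attracting or repelling cycles, its periodic points lie in a hyperbolic set \cite{BS1}.
So $\bigl|\log|\gamma|\bigr|\ge cn$, and \eqref{eq:gap} follows. In Theorem
\ref{th:main}, take $p_j=x^{d_j}-R^{d_j}$ with $R$ large. By \eqref{eq:chain}, we have
$R/2\le|x_j|\le2R$ along periodic orbits. The cone $|dx_j|\ge|dx_{j-1}|$ is then
invariant, and it is expanded by at least $R-C$ at each step. So one eigenvalue has
modulus larger than $d^n$ and the other smaller than $d^{-n}$, which gives
\eqref{eq:gap}.

Formula \eqref{eq:split} at $y=0$, applied to constant families, shows that
$\limsup u_n\le L$ everywhere. By \eqref{eq:gap}, $|\tau_n-\zeta_n|\ge|w_n|/4$ at all
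fixed points of $f^n_{\lambda_*}$. So \eqref{eq:split} also gives
$u_n(\lambda_*)\to L(\lambda_*)$. The $u_n$ are locally uniformly bounded above, and
hence form a relatively compact sequence in $L^1_{\rm loc}(\Lambda)$. Any psh limit $u$
satisfies $u\le L$ and $u(\lambda_*)\ge L(\lambda_*)$. By Theorem
\ref{th:general}(i), $u-L$ is psh. It therefore vanishes by the maximum principle, and
$u_n\to L$.

The points of period less than $n$ number at most $2d^{n/2}$. Their contribution to
$u_n$ is a psh function which is locally uniformly at most $o(1)$ and tends to $0$ at
$\lambda_*$. It thus tends to $0$ in $L^1_{\rm loc}(\Lambda)$. The remaining part of
$u_n$ is
\[
 \frac{\nu(n)}{d^n}\Bigl(\frac1{\nu(n)}\log|p_n^*(\cdot,w_n)|-\frac1n\log|w_n|\Bigr),
\]
and both theorems follow.
\end{proof}

\section{Proof of Theorem \ref{th:rigid}}\label{sec:rigid}

\subsection{Holomorphic moments of $\mu$}

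\begin{lemma}\label{lem:moments}
There is no point $z_*\in\bC^2$ such that $\int P\,d\mu=P(z_*)$ for all polynomials
$P$.
\end{lemma}

\begin{proof}
Such a point would be fixed, since $\mu$ is invariant. After affine changes of the
variables $x_j$ in \eqref{eq:chain}, periodic in $j$, we may assume that the $p_j$ are
monic and that every $x_j$ vanishes at $z_*$. Then $p_j(0)=0$, and every nonconstant
monomial in the $x_j$ has $\mu$-integral zero.

The fixed points of $f^n$ are the solutions of \eqref{eq:chain} with $j\in\bZ/qn\bZ$.
The quotient algebra of this system has the basis $x^\beta$, $0\le\beta_j<d_j$. The sum
of $x^\alpha$ over the fixed points is the trace of multiplication by $x^\alpha$. It is
computed by repeatedly replacing $x_j^{d_j}$ with
\[
 \bigl(x_j^{d_j}-p_j(x_j)\bigr)+x_{j+1}+b_jx_{j-1}.
\]
Call the choice of one of the last two terms a \emph{jump} from $j$ to $j\pm1$.

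Suppose that $\alpha_j<d_j$ for all $j$, and consider a sequence of replacements
leading from $x^{\alpha+\beta}$ to $x^\beta$. Let $o_j$ and $i_j$ be its numbers of
jumps out of and into $j$. Then $d_jo_j\le\alpha_j+i_j$, which implies $o_j\le i_j$.
Since $\sum o_j=\sum i_j$, we get $o_j=i_j$, and then $(d_j-1)o_j\le\alpha_j$. So no
jump starts or ends outside the support of $\alpha$. The normalized trace is therefore
unchanged if we delete the variables and equations outside this support. By (F3),
$\int x^\alpha d\mu$ is the mean of $x^\alpha$ over the solutions of the truncated
system.

Taking $x^\alpha=x_j^k$ with $0<k<d_j$, we see that the first $d_j-1$ power sums of the
roots of $p_j$ vanish. Hence $p_j=x^{d_j}$. Next take
$x^\alpha=x_0^{d_0-1}x_1^{d_1-1}$. The truncated system is $x_0^{d_0}=x_1$,
$x_1^{d_1}=b_1x_0$. It has $d_0d_1-1$ nonzero solutions, and $x^\alpha=b_1$ at each of
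them. So $\int x^\alpha d\mu=b_1\bigl(1-1/(d_0d_1)\bigr)\ne0$, a contradiction.
\end{proof}

\subsection{Jensen measures and the proof of Theorem \ref{th:rigid}}

A probability measure $\sigma$ on $K$ is a \emph{Jensen measure} for $z\in K$ if
$\phi(z)\le\int\phi\,d\sigma$ for all continuous psh functions $\phi$ on $\bC^2$.

\begin{lemma}\label{lem:jensen}
Let $\mu''$ be an ergodic measure on $K$ of positive entropy. For $\mu''$-almost every
$z$, the only Jensen measure for $z$ is $\delta_z$.
\end{lemma}

\begin{proof}
By Ruelle's inequality, $\mu''$ has one positive and one negative exponent. We use
Lyapunov charts as in \cite[\S2]{BLSb}. Almost every $z$ is the center of an affine
bidisk $B_z$ of diameter at most $1$, with coordinates $(u_z,s_z)\in\overline\bD{}^2$.
The map $f$ sends $B_z$ across $B_{f(z)}$, expanding $u$ and contracting $s$ at uniform
rates. The local unstable manifold is a graph $\gamma_z:\overline\bD\to B_z$ over the
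coordinate $u_z$. For $k,k'\ge1$ put
\[
 B:=\bigcap_{-k'\le i\le k}f^{-i}B_{f^i(z)},\qquad
 u:=u_{f^k(z)}\circ f^k,\qquad s:=s_{f^{-k'}(z)}\circ f^{-k'} .
\]
On $\partial B$ we have $|u|=1$ or $|s|=1$. As $k,k'\to\infty$, the set $B$ shrinks to
$z$, and
\begin{equation}\label{eq:graph}
 \sup_B\|f^k-\gamma_{f^k(z)}\circ u\|\to0 .
\end{equation}
The corresponding statement holds for $f^{-k'}$ and the local stable manifold.

The function $G^+\circ\gamma_z$ does not vanish identically near $0$. Otherwise the
maps $f^k\circ\gamma_z$ would be uniformly bounded there, and Cauchy's estimate would
contradict the positivity of the exponent. By the maximum principle, the open set
$\{G^+\circ\gamma_z>0\}$ meets every circle in $\bD$ centered at $0$.

Fix $\e>0$. For a finite union $F\subset\bD$ of closed disks, let $\omega_F$ be the
continuous function on $\overline\bD$ which equals $1$ on $F$, vanishes on
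$\partial\bD$, and is harmonic elsewhere. By Beurling's projection theorem, we can
choose $F\subset\{G^+\circ\gamma_z>0\}$, with rational centers and radii, such that
$\omega_F(0)>1-\e$. There are only countably many such sets $F$. By Poincar\'e
recurrence, for almost every $z$ there are therefore arbitrarily large $k$ for which
the distance from $\gamma_{f^k(z)}(F)$ to $K$ exceeds a fixed positive number. Choose
$F'$ and $k'$ in the same way for $f^{-1}$. By \eqref{eq:graph}, we have $u\notin F$
and $s\notin F'$ on $K\cap B$ when $k$ and $k'$ are large.

Define
\[
 \phi:=\max\{0,\ \omega_F(u)+\omega_{F'}(s)-1-\e\}\ \text{ on }B,
 \qquad\phi:=0\ \text{ elsewhere}.
\]
This function vanishes near $\partial B$, so it is continuous, and it is psh near $K$.
Moreover $\phi\le1$ and $\phi(z)\ge1-3\e$. For large $C$, the function
$\max\{\phi,\,C(G^++G^-)-1\}$ is psh on $\bC^2$ and equals $\phi$ on $K$. Hence every
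Jensen measure $\sigma$ for $z$ satisfies $\sigma(B)\ge1-3\e$. Let $k,k'\to\infty$, and
then let $\e\to0$ along a sequence.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:rigid}]
The measure $\mu'$ is carried by $K$. The continuous psh functions form a convex cone
which contains the constants and is stable under maxima. The dilation theorem for such
cones \cite[Chapter XI]{Me} says that, under our hypothesis,
$\mu=\int\sigma_z\,d\mu'(z)$ for a measurable family of Jensen measures $\sigma_z$ for
$z$. Equivalently, there is a probability measure $J$ on $K\times K$, with marginals
$\mu'$ and $\mu$, such that
\[
 \int\psi(z)\bigl(\phi(z')-\phi(z)\bigr)\,dJ(z,z')\ge0
\]
for all continuous $\psi\ge0$ and all continuous psh $\phi$. The set of these measures
$J$ is convex, compact and preserved by $f\times f$. So we may take $J$ invariant, and
then $\sigma_{f(z)}=f_*\sigma_z$ almost everywhere.

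For almost every ergodic component $\mu''$ of $\mu'$, the measure
$\int\sigma_z\,d\mu''(z)$ is invariant. These measures average to the ergodic measure
$\mu$, so almost all of them equal $\mu$. Suppose that such a component $\mu''$ has
zero entropy. Then it is disjoint from the Bernoulli measure $\mu$ \cite{Fu}, that is,
their only joining is the product. Thus $\sigma_z=\mu$ for $\mu''$-almost every $z$.
The Jensen inequality for $\pm\operatorname{Re}P$ now contradicts Lemma
\ref{lem:moments}. So $\mu''$ has positive entropy, and Lemma \ref{lem:jensen} gives
$\mu''=\int\sigma_z\,d\mu''(z)=\mu$.
\end{proof}

\appendix
\section{Proofs of the entropy preliminaries}\label{sec:app}

We keep the notation of Subsection \ref{sec:entropy}. Let $F$ be a $C^\infty$ self-map
of a large real $6$-torus which agrees with $(\lambda,z)\mapsto(\lambda,f_\lambda(z))$
near $\overline\Delta\times2V$.

\begin{proof}[Proof of Lemma \ref{lem:birkhoff}]
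The function $\psi=\pm\bigl(\phi-\int\phi(\lambda,\cdot)\,d\mu_\lambda\bigr)$ is
continuous; we treat each sign separately. The invariant probability measures on
$\overline\Delta\times V$ for which $\int\psi\ge\e$ form a compact set. By (F2), each
of them has entropy less than $\log d$. Entropy is upper semicontinuous for $C^\infty$
maps \cite{Ne}, so it is at most $\log d-2\eta$ on this set, for some $\eta>0$.

Consider $(n,r)$-separated sets of orbits on which the mean of $\psi$ is at least $\e$.
By Misiurewicz's proof of the variational principle, their exponential growth rate is
at most the entropy of a limit of their empirical measures. This limit belongs to the
compact set above, so the rate is at most $\log d-2\eta$ for every $r$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:valence}]
Fix $\e>0$. We use Yomdin's theorem in the following form \cite{Yo,Bu}. If $r$ is small
and $n$ is large, every Bowen ball of $F$ of length $n$ and radius $20r$ is covered by
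at most $e^{\e n/4}$ maps $\varphi$ defined on $[0,1]^6$ with
$\|D(F^i\circ\varphi)\|\le1$ for all $i<n$. Hence, in a $3r$-box meeting $Y_n$, the
complex threefold of orbit segments has volume at most $Cn^3e^{\e n/4}$. In such a box,
$\|\Phi_n\|\le e^{Cn}$.

Let $B$ be the concentric $2r$-box. Let $H$ be a compact set of regular values of
$\Phi_n$, each with more than $e^{\e n}$ preimages in $B$. Let $h$ be the regularized
relative extremal function of $H$ in the ball of radius $2e^{Cn}$. Then $-1\le h\le0$,
and $(\ddc h)^3$ is carried by $H$ and has mass $\operatorname{Cap}(H)$. We apply the
Chern--Levine--Nirenberg inequality on the threefold, with cutoff functions that are
products of functions of one coordinate. Their Hessians are $O(n/r^2)$, so
\[
 e^{\e n}\operatorname{Cap}(H)\le\int_B\bigl(\ddc(h\circ\Phi_n)\bigr)^3
 \le n^Ce^{\e n/4}.
\]
The volume--capacity inequality \cite[\S6.1]{ACKPZ} states that a subset $H$ of a ball
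in $\bC^3$ has relative volume at most $C\exp(-c\operatorname{Cap}(H)^{-1/3})$. So $H$
has volume at most $e^{Cn}\exp(-ce^{\e n/6})$.

There is a collection of $e^{Cn}$ boxes $B$ such that each $r$-box meeting $Y_n$ lies
in one of them. The exceptional values for this $\e$ thus form a set of doubly
exponentially small volume. Let $\cE_n$ consist of the critical values and of these
sets for $\e=1,\frac12,\dots,\frac1{j_n}$, where $j_n\to\infty$ slowly enough.
\end{proof}

From now on assume that $|b|\le d^{1/4}$ on $\overline\Delta$, and write $f=f_\lambda$.
We say that $z$ is \emph{$k$-critical} if $f^i(z)\in V$ for $|i|\le k$ and some unit
vector $\xi$ satisfies
\[
 \|Df^i(z)\xi\|\le2d^{i/4},\qquad\|Df^{-i}(z)\xi\|\le2|b|^{-i/2}\qquad(0\le i\le k).
\]
The next lemma combines Gromov's entropy bound \cite{Gr} with the estimate on which
Dujardin's intersection theory of laminar currents is based \cite{Du}; compare
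\cite[\S3]{DDK}.

\begin{lemma}\label{lem:critical}
There is $\kappa>0$ such that the following holds for every $r\in(0,1)$, with a
constant $C_r$ independent of $\lambda$. The orbit segments of length $j$ in $V$ are
covered by $C_rj^2d^j$ $r$-boxes. The segments $(f^i(z))_{|i|\le k}$ of $k$-critical
points are covered by $C_rd^{2k}e^{-\kappa k}$ $r$-boxes.
\end{lemma}

\begin{proof}
Let $\omega_i=\ddc\|f^i\|^2$. By B\'ezout's theorem, $\omega_i\wedge\omega_j$ has mass
at most $Cd^{|j-i|}$ on $f^{-i}(2V)\cap f^{-j}(2V)$. By Lelong's inequality, a complex
surface in a Euclidean space of any dimension has volume at least $cr^4$ in a ball of
radius $r/2$ centered on it. Applied to the surface of orbit segments, these two facts
bound the size of an $r$-separated set and give the first assertion.

For the second, we may assume that $k$ is large. Let $l_1=\lfloor\delta k\rfloor$ and
$l_2=\lfloor\delta l_1\rfloor$, where $\delta>0$ is small. Choose $C_0$, independent of
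$\delta$, so large that every point within distance $1/N$ of a $k$-critical point,
where $N=C_0^{l_1}$, satisfies
\begin{equation}\label{eq:relaxed}
 \|Df^{-l_1}\xi\|\le3|b|^{-l_1/2},\qquad\|Df^{l_2}\xi\|\le3d^{l_2/4}
\end{equation}
for some unit vector $\xi$. Let $X$ be the set of points satisfying \eqref{eq:relaxed}
whose iterates $f^i$, $|i|\le k$, lie in $2V$. Apply Lelong's inequality to the image
of $z\mapsto(Nz,(f^i(z))_{|i|\le k})$. The number of boxes needed is at most
\[
 C_r\int_X\Bigl(N^2\omega_0+\sum_{|i|\le k}\omega_i\Bigr)^2 .
\]
The terms $\omega_i\wedge\omega_j$ with $|j-i|\le3k/2$ contribute at most
$C_rk^2N^4d^{3k/2}$, which is acceptable when $\delta$ is small. It remains to show that
\begin{equation}\label{eq:far}
 \int_X\omega_i\wedge\omega_j\le Cd^{j-i}e^{-ck}\qquad(i<-k/2,\ j>k/2).
\end{equation}

The form $\omega_i$ is an integral of currents $[f^{-i}D]$, where $D$ is a line
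parallel to a coordinate axis. Fix $D$, and put $W_t=f^{t-i}(D)$. This is a polynomially
embedded copy of $\bC$, of degree at most $d^{t-i}$. Let $\Sigma(t,l)$ be the set of
points of $W_t\cap2V\cap f^l(2V)$ at which the unit tangent vector $v$ of $W_t$
satisfies $\|Df^{-l}v\|\ge d^{-l/3}$. If $z\in X\cap W_0$ is not in $\Sigma(0,l_1)$,
then
\[
 |\det(v,\xi)|=|b|^{l_1}\,|\det(Df^{-l_1}v,Df^{-l_1}\xi)|\le3d^{-l_1/5}.
\]
It follows that $\|Df^{l_2}v\|\le3d^{l_2/4}+3C^{l_2}d^{-l_1/5}\le d^{l_2/3}$, for small
$\delta$ and large $k$. In other words, $f^{l_2}(z)\in\Sigma(l_2,l_2)$. Where
$f^{j-t}$ takes values in $2V$, we have $\omega_{j-t}\le Cd^{j-t}\ddc G_{j-t}$. So
\eqref{eq:far} follows once we prove, for $(t,l)=(0,l_1)$ and $(t,l)=(l_2,l_2)$, that
\begin{equation}\label{eq:sigma}
 \int_{\Sigma(t,l)}\ddc G_{j-t}\le Cd^{t-i}e^{-ck}.
\end{equation}

Put $\varrho=d^{-l/6}$. Cover the two projections of $2V$ by disks $Q$ of radius
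$\varrho$ such that the disks $3Q$ have bounded overlap. Consider all components of the
sets $W_t\cap(3Q\times\bC)$ which contain a point of $\Sigma(t,l)$ above $Q$. We claim
that their first projections have total area at most $Cd^{t-i}\varrho^2$, counted with
multiplicity.

The first projection is a polynomial of degree at most $d^{t-i}$ on $W_t\simeq\bC$, and
we may assume that it is nonconstant. A component of degree $e\ge2$ contains $e-1$ of
its critical points. So these components have total degree at most $Cd^{t-i}$. A
component of degree one is a graph over $3Q$. Composing the graph with $f^{-l}$ gives a
holomorphic disk whose derivative has norm at least $d^{-l/3}$ at a point of $Q$ that
is sent into $2V$. By the area--diameter inequality \cite[Appendix]{BD} and Cauchy's
estimate, this disk has Fubini--Study area at least $c\varrho^2d^{-2l/3}=cd^{-l}$.
These disks lie in $W_{t-l}$, whose area is at most $d^{t-l-i}$, and they have bounded
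overlap. So there are at most $Cd^{t-i}$ of them, and the claim follows.

The same holds for the second projection. Consequently the components $W$ of the sets
$W_t\cap(2Q\times2Q')$ which meet $\Sigma(t,l)\cap(Q\times Q')$ have total area at most
$Cd^{t-i}\varrho^2$. By (F1), the oscillation of $G_{j-t}$ on $2Q\times2Q'$ is at most
$C(\varrho^c+d^{t-j})\le Ce^{-ck}$. Integration by parts against a cutoff function
gives
\[
 \int_{W\cap(Q\times Q')}\ddc G_{j-t}\le Ce^{-ck}\varrho^{-2}\operatorname{area}(W).
\]
Summing over these components proves \eqref{eq:sigma}.
\end{proof}

The decomposition of orbits in the last proof is modeled on the neutral blocks of
Buzzi--Crovisier--Sarig \cite{BCS}.

\begin{proof}[Proof of Proposition \ref{prop:ld}]
Shrink $\Delta$ so that $|b|\le\min\{d^{1/4},e^{\ell/2}\}$. Choose $\ell'>\ell$ and
$\e>0$ with
\begin{equation}\label{eq:eps}
 (1-\e)L(\lambda_0)+\e\bigl(\log|b(\lambda_0)|-L(\lambda_0)\bigr)>\ell' .
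\end{equation}
Let $\|E_n(\lambda,z)\|\le\rho$, and extend the sequence $(z_i,Df(z_i))_{0\le i<n}$
periodically to $\bZ$. If $A$ is large, then for $|i|\le2n$ these points, and the
products of these matrices, agree with those of the true orbit of $z$ up to errors
$e^{-An/2}$.

Let $e^{n\gamma}$ be the spectral radius of $Df^n(z)$. Let $(\xi_i)_{i\in\bZ}$ be the
orbit of a corresponding eigenvector under the periodic sequence of matrices. Put
\[
 \gamma':=\min\{\gamma,\tfrac14\log d\}\ge\tfrac12\log|b|,\qquad
 S_i:=\log\|\xi_i\|-i\gamma' .
\]
The difference $S_{i+n}-S_i$ is a nonnegative constant. So there is a last index
$s(t)\in(t-n,t]$ at which $S$ attains its maximum over $(-\infty,t]$. Given $k_0$, we
call $t\in\bZ/n\bZ$ \emph{slow} if $t-s(t)\ge k_0$.

\emph{Orbits with more than $\e n$ slow times.} If $t$ is slow, then $f^{s(t)}(z)$ is
$k$-critical for $k=\lfloor(t-s(t))/2\rfloor$. The arc $[s(t)-k,s(t)+k]$ of $\bZ/n\bZ$
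has length at least $k_0$, and its concentric triple contains $t$. By Vitali's lemma,
there are disjoint arcs of this kind of total length at least $\e n/10$. There are at
most $n/k_0$ of them.

Fix $\lambda$ and $r$, and apply Lemma \ref{lem:critical} to these arcs and to the gaps
between them. The number of possible positions of the arcs and the product of the
factors $C_r$ and $j^2$ grow at exponential rates which tend to $0$ as
$k_0\to\infty$. So for $k_0=k_0(r)$ large, the orbits in question are covered by
$d^ne^{-\kappa\e n/30}$ $r$-boxes. We now fix the $r$ given by Lemma \ref{lem:valence}
for $\Phi_n=(\lambda,E_n)$ and the exponent $\kappa\e/60$, and then fix $k_0$. For
$(\lambda,a)\notin\cE_n$ with $\|a\|\le\rho$, at most $d^ne^{-\kappa\e n/60}$ solutions
of $E_n(\lambda,z)=a$ have more than $\e n$ slow times.

\emph{The other orbits.} If $t$ is not slow, then
\begin{equation}\label{eq:backward}
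 \|\xi_{t-i}\|\le C(k_0)\,|b|^{-i/2}\|\xi_t\|\qquad\text{for all }i\ge0 .
\end{equation}
We claim that an orbit with at most $\e n$ slow times has $\gamma>\ell'$, provided that
$n$ is large, $\lambda$ is close to $\lambda_0$, and $\frac1n\sum\delta_{z_t}$ is close
to $\mu_{\lambda_0}$. Suppose not, and take a limit of the measures
$\frac1n\sum\delta_{(z_t,[\xi_t])}$ along a sequence of counterexamples. This limit is
an invariant lift of $\mu_{\lambda_0}$ to the projectivized tangent bundle. It is
therefore a convex combination of the lifts to the unstable and stable directions. The
closed condition \eqref{eq:backward} fails for almost every stable direction, so the
stable lift has weight at most $\e$. Now $\gamma$ is the integral of the continuous
function $\log(\|Df\,\xi\|/\|\xi\|)$ against the measures above. Its limit is thus at
least the left side of \eqref{eq:eps}, a contradiction.

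Shrink $\Delta$ again. By Lemma \ref{lem:birkhoff}, applied to finitely many functions,
the orbits whose empirical measures are not close enough to $\mu_{\lambda_0}$ form thin
sets. Hence there is $\eta>0$ with the following property. For $(\lambda,a)\notin\cE_n$
with $\|a\|\le\rho$, all but at most $d^ne^{-\eta n}$ of the $d^n$ distinct solutions
of $E_n(\lambda,z)=a$ have $\gamma>\ell'$. At these solutions,
\[
 |\tau_n|\ge\tfrac12e^{\ell'n},\qquad|\det D_zE_n|=|1-\tau_n+b^n|\ge1 .
\]

Finally, $\cE_n$ has volume at most $e^{-n^2}$. So for every $\lambda$ in a slightly
smaller disk, the point $(\lambda,0)$ is within distance $\rho$ of a pair as above. The
first and second derivatives of $E_n$ and $\tau_n$ are at most $e^{Cn}$ on the
$e^{-Cn}$-neighborhood of each solution, with $C$ independent of $A$. If $A$ is large,
the quantitative implicit function theorem continues each solution with $\gamma>\ell'$
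over the ball of radius $4\rho$ around that pair, and $\tau_n$ varies by at most $1$
along it. The continued solutions remain nondegenerate, so their graphs are disjoint.
\end{proof}

\end{document}
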